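# Quantitative group testing at the information limit: efficient designs, an adaptive converse, and optimal binary $B_k$ codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on recovering labels from pooled counts.

1. A non-adaptive polynomial-time scheme attains the information-theoretic threshold of the pooled data problem, including its constant, in every sparsity regime.
2. No adaptive algorithm, of any running time, beats this threshold.
3. A deterministic non-adaptive polynomial-time scheme recovers *every* set of at most $k$ defectives among $n$ items from $(2+o(1))k\log n/\log k+O(k)$ tests.

The third result shows that the optimal rate of binary $B_k$ codes is $(1+o(1))\log_2k/(2k)$, twice the random-coding rate that has been the best known, to first order, since 1981.

## 1. Introduction

### 1.1 The problem

Fix $d\ge1$. Each of $n$ items has a label $\sigma_i\in\{0,\dots,d\}$. The label counts $k_0\ge k_1\ge\dots\ge k_d$ are known, and $\sigma$ is uniform among the labelings with these counts. A *test* is a subset of the items, and it returns the number of items of each label in that subset. This is the *pooled data problem*. The case $d=1$ is *quantitative group testing*, or coin weighing with a spring scale. There the items with label 1 are called *defective*.

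Put $k=k_1$ and $\ell=\log(n/k)\ge\log 2$. Logarithms are natural unless marked. Asymptotics are as $k\to\infty$, uniformly in $n$ and the other counts. For $I\subseteq\{0,\dots,d\}$ define

$$N_I=\frac{(\sum_{a\in I}k_a)!}{\prod_{a\in I}k_a!},\qquad m^*=\frac{2}{\log k}\,\max_{|I|\ge2}\frac{\log N_I}{|I|-1}.$$

For $d=1$ this is $m^*=2\log\binom nk/\log k$. In general we have $N_I\le\binom nk^{|I|-1}$, $N_{\{0,1\}}\ge(1+k_0/k)^k$ and $k_0\ge n/(d+1)$. Hence

$$m^*=\Theta\Big(\frac{k\ell}{\log k}\Big),\qquad\text{and}\qquad m^*\sim\frac{2k\ell}{\log k}\ \text{ if }\ell\to\infty. \tag{1}$$

### 1.2 Previous results

**Efficient recovery.** With unlimited computation, $m^*$ is known to be the non-adaptive threshold for $k=n^\theta$ with $0<\theta<1$ [7, 12, 14]. The same holds when all counts are linear in $n$ [10, 25].

For $k=n^\theta$, the best polynomial-time scheme is due to Hahn-Klimroth, van der Hofstad, Müller and Riddlesden [17]. It uses

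$$(1+\varepsilon)\,\frac{1+\sqrt\theta}{1-\sqrt\theta}\,m^*$$

tests. Their main open question is whether the remaining factor reflects a computational barrier. In the linear regime, polynomial-time schemes attain the order $n/\log n$ [29]; see also [28]. For two equally frequent labels, the classical constructions [5, 23] attain the constant.

**Adaptive tests.** Bshouty [4] finds $k=o(n)$ defectives adaptively with $(2+o(1))k\ell/\log k$ tests. The known adaptive lower bound is the counting bound, which is half of this [1, 4, 28]. The lower bounds with constant 2, due to Erdős and Rényi [11] and Djackov [7], assume non-adaptive tests.

**Zero error.** Suppose one non-adaptive design must work for every set of $k$ defectives. The known bounds on the number of tests are $(2-o(1))k\ell/\log k$ and $(4+o(1))k\ell/\log k$ [7, 9, 15]. The upper bound comes from random coding and has no efficient decoder. For $k\le n^{1-\delta}$, the best polynomial-time schemes we know use order $k\log n$ tests, through Bose–Chowla sets [3] or BCH codes.

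The same gap is a classical problem in coding theory. A *binary $B_k$ code* is a set $\mathcal C\subseteq\{0,1\}^m$ whose multisets of size $k$ have distinct sums in $\mathbb Z^m$. Let $R_k$ be the upper limit, as $m\to\infty$, of the largest rate $\log_2|\mathcal C|/m$. It was known that

$$(1-o(1))\frac{\log_2k}{4k}\le R_k\le(1+o(1))\frac{\log_2k}{2k}. \tag{2}$$

The lower bound is due to D'yachkov and Rykov [9], with a lower-order improvement by Poltyrev [24]. The upper bound is the entropy bound. Changing the distribution used in random coding does not improve the rate, and the known explicit codes have rate $1/k$ [16].

### 1.3 New results

**Theorem 1 (efficient recovery at the threshold).** Fix $d$ and $\varepsilon>0$. There is a randomized non-adaptive design with at most $(1+\varepsilon)m^*$ tests from which $\sigma$ is recovered exactly with probability $1-o(1)$. Construction and decoding take time $n^{O_d(1)}$. If $\ell\ge\sqrt{\log k}$, and in particular if $k=n^\theta$, the design is deterministic.

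**Theorem 2 (adaptivity does not help).** Fix $d$ and $0<\varepsilon<1$. Every adaptive randomized algorithm that makes at most $(1-\varepsilon)m^*$ tests recovers $\sigma$ with probability $o(1)$.

Theorem 1 answers the question of [17]. Theorem 2 shows that Bshouty's algorithm is optimal, including its constant. Taking $d=1$ and $k=\lfloor n/2\rfloor$, it also shows that the Erdős–Rényi coin-weighing problem needs $(2-o(1))n/\log_2n$ weighings even adaptively.

Call a vector $x\in\mathbb Z_{\ge0}^n$ *admissible* if $\sum_ix_i\le k$.

**Theorem 3 (zero error).** For every $n\ge k$ there is a matrix $A\in\{0,1\}^{m\times n}$ with

$$m\le(1+o(1))\Big(\frac{2k\log n}{\log k}+3k\Big)$$

such that $Ax$ determines every admissible $x$. The $o(1)$ depends only on $k$. Construction and decoding are deterministic and take time $n^{O(1)}$, with an absolute exponent.

**Corollary 4.**

(a) $R_k=(1+o(1))\log_2k/(2k)$.

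(b) If $k\to\infty$ and $k=n^{o(1)}$, then zero-error recovery of $k$ defectives takes $(2+o(1))k\log n/\log k$ tests, with or without adaptivity. This is attained in polynomial time.

(c) For fixed $\delta>0$ and $2\le k\le n^{1-\delta}$, a deterministic non-adaptive polynomial-time scheme has zero error and uses the optimal order $O(k\ell/\log k)$ of tests.

*Proof.* For (a), the columns of $A$ form a $B_k$ code. Let $n\to\infty$ with $k$ fixed, and use the upper bound in (2). Part (b) follows from Theorems 2 and 3. Part (c) follows from Theorem 3 for large $k$ and from BCH codes for bounded $k$. ∎

For $k=n^\theta$, Theorem 3 uses $(2/\theta+3+o(1))k$ tests. For every $\theta$ this is fewer than [17] needs for a *random* defective set. For $\theta<2/7$ it also beats the non-constructive zero-error bound.

### 1.4 Methods and credit

Section 2 shows that one ordinary test can do the work of one test with integer weights as large as $k^{1/2-o(1)}$, provided each item lies in few weighted tests. Large weights also drive the constructions of [4, 5, 23], where decoding proceeds by back-substitution. Our simulation is an exact matrix factorization, which the zero-error construction needs.

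Theorem 1 combines this simulation with small block codes; compare [21, 26]. Its rank count in the dense case follows [10]. Theorem 2 is a martingale argument in the spirit of the dependence-balance bounds for channels with feedback [18].

For Theorem 3 we compute the first $k$ power sums of the defective set from a sparse integer matrix with almost no redundancy. The proof borrows four ideas:

- Kronecker substitution and Chinese remaindering, from Kedlaya and Umans [22];
- windowing, from the non-uniform Fourier transform [8];
- interpolation along curves, from Bhargava, Ghosh, Kumar and Mohapatra [2];
- multiplication through function fields, from Chudnovsky and Chudnovsky [6].

We use two standard decoding facts.

**(Newton)** Let $\alpha_i$ be distinct nonzero elements of a finite field of characteristic greater than $L$. Let $x_i\ge0$ be integers with $\sum x_i\le L$. Then the sums $\sum_ix_i\alpha_i^\nu$ for $1\le\nu\le L$ determine $x$ in polynomial time. Indeed, Newton's identities give $\prod_i(1-\alpha_iT)^{x_i}$, and trial division gives the exponents.

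**(BCH)** There is an explicit binary matrix with $t\lceil\log_2(n+1)\rceil$ rows such that every vector in $\mathbb F_2^n$ of weight at most $t$ can be recovered in polynomial time from its image modulo 2.

## 2. Weighted tests from ordinary tests

An integer matrix $S$ with $n$ columns has *cost at most $m$* if $S=CA$, where $A\in\{0,1\}^{m\times n}$ and $C$ is an integer matrix. Then $m$ tests reveal $Sx$ for every $x$. The factorizations below are computable in polynomial time.

**Lemma 5.** Let $q$ be prime and $1\le W\le q$. Suppose $S$ has $q^2$ rows, and each column has at most one nonzero entry, of absolute value at most $W$. Then $S$ has cost at most $q^2+Wq+1$.

*Proof.* Index the rows by the points of the plane $\mathbb F_q^2$. First suppose that all entries are nonnegative. Let $A$ have one row $A_z$ for each point $z$, and one row $A_\lambda$ for each of the $Wq$ lines with slope in $\{1,\dots,W\}$.

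Suppose column $i$ of $S$ has the entry $w$ at the point $z_i$. Take the $w$ lines through $z_i$ with slopes $1,\dots,w$. In column $i$ of $A$, put a 1 at each of these lines, and at each of their points other than $z_i$. Zero columns remain zero. Then

$$S_z=\sum_{\lambda\ni z}A_\lambda-A_z\qquad\text{for every point }z.$$

To check this in column $i$, note that the right side equals $w$ at $z=z_i$. Any other point lies on at most one chosen line, so there the right side is $1-1$ or $0-0$.

For a negative entry $w$, construct the column for $|w|$ and negate it. The identity still holds. Let $\chi$ be the row vector indicating the negated columns. Adding $\chi$ to every row gives a $0/1$ matrix. We include $\chi$ as one more test, so that it can be subtracted again. ∎

**Lemma 6.** Let $R\to\infty$ and $t=R^{o(1)}$. Suppose $S\in\mathbb Z^{R\times n}$ has at most $t$ nonzero entries per column, each of absolute value at most $M$, where $M\geq1$. Then $S$ has cost at most

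$$(1+o(1))\,R\,\Big(\frac{2\log M}{\log R}+1\Big).$$

*Proof.* Choose a prime $u\in[t\log R,\,2t\log R]$. Let $q$ be the least prime with $u^3q^2\ge R$, and put $W=\lfloor q/\log R\rfloor$. By the prime number theorem, $u^3q^2\sim R$. Also $\log W\sim\frac12\log R$.

Expand the absolute values of the entries in base $W$, keeping their signs. This writes $S$ as an integer combination of at most $\log M/\log W+1$ matrices, each with at most $t$ nonzero entries per column and with entries bounded by $W$. So it suffices to prove that the cost is $(1+o(1))R$ when $M\le W$.

Pad $S$ with zero rows and index its rows by $(g,z)\in\mathbb F_u^3\times\mathbb F_q^2$. We use the lines of $\mathbb F_u^3$ with directions $(1,c,c^2)$, for $1\le c\le2t$. There are $2tu^2$ such lines. No three of these directions are coplanar.

Consider a column whose nonzero entries lie at $(g_1,z_1),\dots,(g_s,z_s)$, where $s\le t$ and the $g_j$ may repeat. Choose lines $\lambda_j\ni g_j$ in turn, so that $\lambda_j\setminus\{g_j\}$ misses all earlier lines. An earlier line through $g_j$ excludes only its own direction. An earlier line not through $g_j$ spans a plane with $g_j$, and so excludes at most two directions. Hence a choice is always available.

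Define matrices $T^\lambda$ and $T^g$, each with $q^2$ rows, as follows. For each column and each $j$, copy the $j$-th nonzero entry into row $z_j$ of the same column of $T^{\lambda_j}$. Do the same in $T^g$ for every $g\in\lambda_j\setminus\{g_j\}$. All other entries are zero.

The punctured lines are disjoint, so each of these matrices has at most one nonzero entry per column. Since

$$\mathbf 1[g\in\lambda_j]-\mathbf 1[g\in\lambda_j\setminus\{g_j\}]=\mathbf 1[g=g_j],$$

the block of rows of $S$ indexed by $g$ equals $\sum_{\lambda\ni g}T^\lambda-T^g$. By Lemma 5, the total cost is at most $(u^3+2tu^2)(q^2+Wq+1)\sim R$. ∎

## 3. Proof of Theorem 1

We will choose a prime $q=k^{1/2-o(1)}$. Split the items into $B=q^2$ blocks whose sizes differ by at most one. Put $W=\lfloor q/\log k\rfloor$, so that $\log W\sim\frac12\log k$.

Given weights $w_i\in\{0,\dots,W\}$, Lemma 5 provides $(1+o(1))B$ tests that reveal

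$$\sum_{i\in\text{block}}w_i\,\mathbf 1[\sigma_i=a]\qquad\text{for every block and every label }a. \tag{3}$$

The count $X$ of a label in a block is hypergeometric. It therefore satisfies the Chernoff bound $\Pr(|X-\mathbb EX|\ge t)\le2\exp(-t^2/(2\mathbb EX+t))$.

### 3.1 The case $\ell\ge\sqrt{\log k}$

Choose $q$ with $B\sim k/\log^2k$, and put $L=\lceil k/B+\log^{7/4}k\rceil\sim k/B$. By the Chernoff bound and a union bound, with probability $1-o(1)$ every block has at most $L$ items of each nonzero label. Assume this holds.

Choose a prime $P$ with $\lceil n/B\rceil<P\le2\lceil n/B\rceil$. Then $P>L$ and $\log P=\ell+O(\log\log k)\sim\ell$. Give the items of each block distinct nonzero elements $\alpha_i\in\mathbb F_P$.

Let $\beta=\lceil\exp(\log^{1/4}k)\rceil$. Write the residues $\alpha_i,\alpha_i^2,\dots,\alpha_i^L$ in base $\beta$. This gives each item a string of

$$L\lceil\log P/\log\beta\rceil\sim L\ell/\log\beta$$

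digits. Cut the string into groups of $\lfloor\log W/\log(L\beta)\rfloor\sim\log k/(2\log\beta)$ digits, and read each group as an integer in base $L\beta$. Each item now has $(2+o(1))L\ell/\log k$ weights, all less than $W$.

Apply (3) once for each group. The number of tests is

$$(2+o(1))\,BL\ell/\log k\sim m^*.$$

Adding at most $L$ of these weights produces no carries in base $L\beta$. So we obtain every digit sum. From these we obtain the first $L$ power sums modulo $P$ of each nonzero label in each block. By (Newton), they determine $\sigma$.

### 3.2 The case $\ell<\sqrt{\log k}$

Choose $q$ with $B\sim(1+\varepsilon/2)m^*$. Put $\mu=k/B$ and $\Delta=\mu^{2/3}$. By (1), $\mu\ell=\Theta(\log k)$, so $\mu=\Omega(\sqrt{\log k})$.

Call a labeling of a block *typical* if its label counts satisfy $|c_a-k_a/B|\le\Delta$ for all $a$. Apply the Chernoff bound to the nonzero labels, whose counts determine the count of label 0. It shows that the true labeling of a block is typical except with probability $\exp(-\Omega(\mu^{1/3}))$.

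**Counting typical labelings.** We claim that for typical counts and every nonempty $I$,

$$\log\frac{(\sum_{a\in I}c_a)!}{\prod_{a\in I}c_a!}\le\frac{\log N_I}{B}+o(\log k)\le\frac{|I|-1}{1+\varepsilon/2}\log W+o(\log k). \tag{4}$$

The second inequality follows from the definitions of $m^*$ and $B$. For the first, let

$$\mathcal H(c)=\sum_{a\in I}c_a\log\frac{\sum_{b\in I}c_b}{c_a}.$$

The left side of (4) is at most $\mathcal H(c)$. Stirling's formula gives $\mathcal H((k_a)_{a\in I})=\log N_I+O(\log n)$. The function $\mathcal H$ is homogeneous of degree one, and its partial derivatives are $\log(\sum_bc_b/c_a)\ge0$.

Raise the coordinates one at a time from $k_a/B$ to $k_a/B+\Delta$. Their sum stays below $2n/B$, so each step increases $\mathcal H$ by at most

$$\int_0^\Delta\log\frac{2n}{Bx}\,dx=O(\Delta(\ell+\log\mu))=o(\mu\ell)=o(\log k).$$

This proves (4). There are $k^{o(1)}$ typical count vectors. Taking $I=\{0,\dots,d\}$ shows that a block has at most $k^{d/2+o(1)}$ typical labelings, and we can list them in polynomial time.

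**A first estimate.** Choose the weights $w_i$ independently and uniformly from $\{1,\dots,W\}$, and apply (3) once. In each block, output a typical labeling consistent with the observations. If there is none, output zeros.

Fix a block whose true labeling $\sigma$ is typical, and let $\tau\ne\sigma$ be another typical labeling of it. Form the graph on the labels with an edge $\{\sigma_i,\tau_i\}$ whenever $\sigma_i\ne\tau_i$. Let $\mathcal P$ be its partition into components, and put $\kappa=\sum_{I\in\mathcal P}(|I|-1)\ge1$.

Write $\delta_a$ for the $a$-th unit vector. The labeling $\tau$ is consistent exactly when

$$\sum_iw_i(\delta_{\sigma_i}-\delta_{\tau_i})=0.$$

A spanning forest gives $\kappa$ items whose vectors $\delta_{\sigma_i}-\delta_{\tau_i}$ are linearly independent. Given all other weights, at most one choice of their weights solves the equation. So $\tau$ is consistent with probability at most $W^{-\kappa}$.

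For each $I\in\mathcal P$ we have $\tau^{-1}(I)=\sigma^{-1}(I)$. By (4), at most $W^{\kappa/(1+\varepsilon/2)+o(1)}$ typical labelings $\tau$ give the partition $\mathcal P$. The number of partitions is bounded. Hence each block is decoded incorrectly with probability at most

$$\gamma=\exp(-\Omega(\mu^{1/3}))+k^{-\Omega(1)}=\exp(-\Omega(\log^{1/6}k)).$$

**Correcting the errors.** Let $Z$ be the number of nonzero true labels in a block, so that $\mathbb EZ^2=O(\mu^2)$. An incorrectly decoded block contains at most $Z+O(\mu)$ wrong labels. By Cauchy–Schwarz, the expected total number of wrong labels is

$$O(B\mu\sqrt\gamma)=o(k/\log^3k).$$

So with probability $1-o(1)$ there are at most $t=\lceil k/\log^3k\rceil$ wrong labels.

Include in the design the BCH matrix for $t$ errors. Since $\log n\sim\log k$, it adds $O(k/\log^2k)=o(m^*)$ tests. For each label, these tests give the syndrome of the difference between its true and estimated indicator vectors. Decoding these syndromes corrects every error. This proves Theorem 1. ∎

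## 4. Proof of Theorem 2

An adaptive algorithm might make a single answer very unpredictable. We show that the unpredictability of all the answers together has a fixed budget.

We may assume that the algorithm is deterministic and makes exactly $m=\lfloor(1-\varepsilon)m^*\rfloor$ tests. Let $I$ attain the maximum in the definition of $m^*$. Condition throughout on the positions of all labels outside $I$. Then $\sigma$ is uniform on $N_I$ labelings.

Let $I'=I\setminus\{\min I\}$, so that $k_a\le k$ for $a\in I'$. Let $T_t$ be the $t$-th test, and let $\mathcal F_t$ be generated by the first $t$ answers. Define

$$Y_{t,a}=|\{i\in T_t:\sigma_i=a\}|,\qquad \mu_{t,a}=\mathbb E[Y_{t,a}\mid\mathcal F_{t-1}].$$

The set $T_t$ and the numbers $(Y_{t,a})_{a\in I'}$ determine the whole $t$-th answer.

**Claim.** For $a\in I'$ with $k_a>0$,

$$\sum_{t=1}^m\mathbb E(Y_{t,a}-\mu_{t,a})^2\le\tfrac12k_a^2\log(n/k_a). \tag{5}$$

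*Proof.* Define a random probability distribution on the items by

$$p_t(i)=\Pr(\sigma_i=a\mid\mathcal F_t)/k_a.$$

The set $T_t$ is $\mathcal F_{t-1}$-measurable, and $Y_{t,a}$ is $\mathcal F_t$-measurable. Hence $Y_{t,a}=k_a\,p_t(T_t)$ and $\mu_{t,a}=k_a\,p_{t-1}(T_t)$. Pinsker's inequality gives

$$(Y_{t,a}-\mu_{t,a})^2\le\tfrac12k_a^2\,\mathrm{KL}(p_t\,\|\,p_{t-1}).$$

Since $\mathbb E[p_t\mid\mathcal F_{t-1}]=p_{t-1}$, we have

$$\mathbb E\,\mathrm{KL}(p_t\,\|\,p_{t-1})=\mathbb E\,\mathrm{Ent}(p_{t-1})-\mathbb E\,\mathrm{Ent}(p_t),$$

where $\mathrm{Ent}$ is Shannon entropy. The sum over $t$ telescopes. Finally $\mathrm{Ent}(p_0)\le\log n$, and $\mathrm{Ent}(p_m)\ge\log k_a$ because $p_m(i)\le1/k_a$ for every $i$. ∎

The right side of (5) is at most $k^2(\ell+1)$. Labels with $k_a=0$ contribute nothing. Put $M=m|I'|$, which is $\Theta(k\ell/\log k)$ by (1). Then

$$\mathbb E\Big[\frac1M\sum_{t\le m,\ a\in I'}(Y_{t,a}-\mu_{t,a})^2\Big]=O(k\log k).$$

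By Markov's inequality, this average is at most $k\log^2k$ with probability $1-o(1)$. On that event, Cauchy–Schwarz shows that the integer vector $z=(Y_{t,a}-\lfloor\mu_{t,a}\rfloor)_{t,a}$ satisfies $\|z\|_1\le MR$, where $R=\lceil\sqrt k\log k\rceil+1$. The number of such vectors is at most

$$2^M\binom{MR+M}{M}\le(2\mathrm e(R+1))^M=k^{(1/2+o(1))M}\le N_I^{1-\varepsilon+o(1)}.$$

The vector $z$ determines the transcript, because the first $t-1$ answers determine $T_t$ and every $\mu_{t,a}$. So $z$ determines the output. Each value of $z$ therefore accounts for at most one correctly recovered labeling.

The success probability is at most $o(1)+N_I^{-\varepsilon+o(1)}=o(1)$, uniformly over the conditioning. ∎

## 5. Proof of Theorem 3

We assign distinct nonzero field elements $\alpha_i$ to the items, and compute the power sums $\sum_ix_i\alpha_i^\nu$ for $\nu\le k$. The matrix $(\alpha_i^\nu)$ is dense, so Lemma 6 does not apply to it. We replace it by a sparse matrix with almost the same number of rows.

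Throughout this section put

$$v=\lceil\sqrt{\log k}\,\rceil,\qquad h=\lceil(k+1)^{1/(v+4)}\rceil,\qquad D=h^4,$$

$$E=\{0,\dots,h-1\}^v,\qquad\eta=\exp(-\log^3k).$$

Then $h=k^{o(1)}$, and $h$ exceeds every fixed power of $\log k$. Moreover,

$$k<Dh^v\sim k,\qquad(\log k)^{O(v)}=k^{o(1)}.$$

For $e\in E$ write $y^e=y_1^{e_1}\cdots y_v^{e_v}$. Every integer $0\le\nu\le k$ has the form

$$\nu=j+D\sum_{l=1}^ve_lh^{l-1},\qquad0\le j<D,\quad e\in E. \tag{6}$$

Thus $\alpha^\nu=\alpha^jy^e$, where $y_l=\alpha^{Dh^{l-1}}$.

Write $\mathrm i=\sqrt{-1}$, and let $\|\cdot\|$ denote distance to the nearest integer. A *wave* is a function on $E$ of the form $e\mapsto\exp(2\pi\mathrm i\langle\omega,e\rangle)$, with $\omega\in\mathbb R^v$. We allow Gaussian integers below so that we can later work over $\mathbb F_{P^2}$.

### 5.1 Monomials are short sums of waves

**Lemma 7.** Let $2\le P\le\exp(2\log^2k)$ be an integer, and let $w,y_1,\dots,y_v\in\mathbb Z[\mathrm i]$. There is a real function $G$ on $E$ such that

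$$\|\operatorname{Re}(wy^e)/P-G(e)\|\le\eta\qquad(e\in E),$$

and $G$ is a sum of $k^{o(1)}$ waves, each multiplied by a coefficient of modulus at most 1.

*Proof.* Only the residues modulo $P$ matter. So we may take the real and imaginary parts of $w$ and the $y_l$ in $\{1,\dots,P\}$. Then $f(e)=\operatorname{Re}(wy^e)$ is an integer with $|f(e)|\le(2P)^{vh}$.

Let $u=\lceil\log_2((2P)^{vh}/\eta)\rceil=k^{o(1)}$. Let $\mathcal Q$ consist of the $u$ smallest primes not dividing the positive integer $\prod_l|y_l|^2$. They are among the first $u+v\log_2(2P^2)$ primes, so each is $k^{o(1)}$. Their product $\Pi$ is at least $2^u$.

By the Chinese remainder theorem, there are integers $a_q$ with

$$\frac{\lfloor\Pi/P\rfloor}{\Pi}\equiv\sum_{q\in\mathcal Q}\frac{a_q}q\pmod1.$$

The left side differs from $1/P$ by at most $1/\Pi$, and $|f(e)|/\Pi\le\eta$. Multiplying by $f(e)$ shows that

$$G(e)=\sum_{q\in\mathcal Q}\{a_qf(e)/q\}$$

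satisfies the required estimate. Here braces denote fractional parts.

Fix $q\in\mathcal Q$. Each $y_l$ belongs to the unit group of $\mathbb Z[\mathrm i]/q$, an abelian group of order less than $q^2$. Expand the function $z\mapsto\{a_q\operatorname{Re}(wz)/q\}$ in the characters $\chi$ of this group. The coefficients have modulus at most 1. Now substitute $z=y^e$. Each function $\chi(y^e)=\prod_l\chi(y_l)^{e_l}$ is a wave. ∎

### 5.2 All waves are sparse in one small system

The waves in Lemma 7 depend on the item. The next lemma expresses them all in one system of only $(1+o(1))|E|$ functions.

**Lemma 8.** There are $R\sim h^v$ real functions $\phi_j$ on $E$, with $|\phi_j|\le\sqrt2$, that have the following property. Every wave is uniformly within $\eta$ of a linear combination of $k^{o(1)}$ of them, with complex coefficients of modulus at most 2.

*Proof.* Put $a=\lfloor h/\log^5k\rfloor$, $b=\lceil2\log^3k\rceil$ and $H=h+2ab$. Then $H/h=1+O(\log^{-2}k)$, so $R:=H^v\sim h^v$.

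Let $\psi:\mathbb Z\to[0,1]$ be the convolution of the indicator of $[-b(a-1),h-1]$ with $b$ copies of the uniform distribution on $\{0,\dots,a-1\}$. Then $\psi=1$ on $\{0,\dots,h-1\}$, and $\psi$ is supported on at most $H$ consecutive integers. Fourier inversion modulo $H$ gives, for real $\omega$ and integers $0\le x<h$,

$$\exp(2\pi\mathrm i\omega x)=\sum_{j\bmod H}c_j\exp(2\pi\mathrm ijx/H),$$

where

$$c_j=\frac1H\sum_{z\in\mathbb Z}\psi(z)\exp(2\pi\mathrm i(\omega-j/H)z).$$

The Fourier transform of a convolution is a product. The bound for a geometric sum therefore gives

$$|c_j|\le\min\{1,\ (2a\|\omega-j/H\|)^{-b}\}.$$

Call $j$ *near* if $\|\omega-j/H\|<1/a$. There are at most $2H/a+1=O(\log^5k)$ near indices. All other indices have $|c_j|\le2^{-b}$.

Multiply these expansions over the $v$ coordinates, and keep only the terms whose indices are all near. This keeps $(O(\log^5k))^v=k^{o(1)}$ terms. The discarded terms contribute at most $H^v2^{-b}\le\eta$.

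Finally, let $\operatorname{cas}=\cos+\sin$, and set $\phi_j(e)=\operatorname{cas}(2\pi\langle j,e\rangle/H)$ for $j\in(\mathbb Z/H)^v$. The identity

$$\exp(\mathrm it)=\tfrac{1+\mathrm i}2\operatorname{cas}(t)+\tfrac{1-\mathrm i}2\operatorname{cas}(-t)$$

converts the retained terms into the required combination. ∎

### 5.3 Measuring sums of monomials

**Proposition 9.** Let $2\le P\le\exp(2\log^2k)$ be an integer. Give each item $i$ an element $w_i\in\mathbb Z[\mathrm i]/P$ and a vector $y_i\in(\mathbb Z[\mathrm i]/P)^v$. There are

$$(1+o(1))\,h^v\Big(\frac{2\log P}{\log k}+3\Big)$$

tests that determine, for every admissible $x$, all the residues

$$\sum_ix_i\operatorname{Re}(w_iy_i^e)\bmod P\qquad(e\in E). \tag{7}$$

Construction and decoding take deterministic polynomial time.

*Proof.* Combine Lemmas 7 and 8 and take real parts. We obtain an integer $t=k^{o(1)}$ and real numbers $c_{j,i}$ with

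$$\Big\|\frac{\operatorname{Re}(w_iy_i^e)}P-\sum_jc_{j,i}\phi_j(e)\Big\|\le t\eta\qquad(e\in E).$$

Here $|c_{j,i}|\le t$, and for each $i$ the coefficients vanish outside an explicit list of at most $t$ indices $j$.

Put $M=20tkP$. For each listed $j$, let $S_{j,i}$ be an integer within 1 of $Mc_{j,i}$. Put $S_{j,i}=0$ otherwise. After replacing $c_{j,i}$ by $S_{j,i}/M$, the error is at most

$$t\eta+\sqrt2\,t/M\le1/(10kP).$$

The $x_i$ are nonnegative integers with sum at most $k$. Hence

$$\Big\|\frac1P\sum_ix_i\operatorname{Re}(w_iy_i^e)-\frac1M\sum_j(Sx)_j\,\phi_j(e)\Big\|\le\frac1{10P}.$$

So $Sx$ determines (7): round the second term to the nearest multiple of $1/P$.

The matrix $S$ has $R\sim h^v=k^{1-o(1)}$ rows and at most $t=R^{o(1)}$ nonzero entries per column. Its entries are bounded by $tM+1=Pk^{1+o(1)}$. Lemma 6 gives the stated number of tests.

The groups in Lemma 7 have size $k^{o(1)}$, so their characters can be listed. All the numbers $c_{j,i}$ and $\phi_j(e)$ are explicit expressions in rationals and roots of unity, and $(\log k)^{O(1)}$ bits of precision suffice. So the running time is polynomial. ∎

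### 5.4 The case $n\le\exp(\log^2k)$

Choose a prime $P\in(n,2n]$ and put $\alpha_i=i\in\mathbb F_P$. For each $0\le j<D$, apply Proposition 9 with $w_i=\alpha_i^j$ and $y_{i,l}=\alpha_i^{Dh^{l-1}}$.

By (6), this gives all power sums of order at most $k$. Since $P>k$, (Newton) recovers $x$. Since $Dh^v\sim k$, the number of tests is $(1+o(1))k(2\log n/\log k+3)$, as required.

### 5.5 The case $n>\exp(\log^2k)$

Now a prime larger than $n$ may be too large for Proposition 9. We use an extension of a smaller field instead.

Choose a prime $P\equiv3\pmod4$ with $\log P\sim\log^{3/2}k$. Put $Q=P^2$, so that $\mathbb F_Q=\mathbb Z[\mathrm i]/P$. Let $r$ be least with $Q^r\ge4n$. Then $P>k$, $r\to\infty$ and $r\log Q\sim\log n$.

Besides the Riemann–Roch theorem, we use two published facts.

**(F1)** (Garcia, Stichtenoth and Rück [13].) For $j\ge0$ let $F_j=\mathbb F_Q(X_0,\dots,X_j)$, where $X_{l+1}^2=(X_l^2+1)/(2X_l)$. Then $F_j$ has constant field $\mathbb F_Q$, degree $2^j$ over $F_0$, genus at most $2^{j+1}$, and at least $2^{j+1}(P-1)$ rational places.

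**(F2)** ([27, Corollary 5.2.10].) A function field of genus $g$ over $\mathbb F_Q$ has a place of degree $r$ whenever $2g+1\le Q^{(r-1)/2}(Q^{1/2}-1)$.

Take the least $j$ with $2^{j+1}(P-1)\ge2r$, and let $F=F_j$. It has at least $2r$ rational places, and its genus satisfies $g\le4r/(P-1)$. (If $j=0$, then $g=0$.)

By (F2), $F$ has a place $\mathfrak p$ of degree $r$. Let $K=\mathbb F_{Q^r}$ be its residue field, and let $\pi$ denote evaluation at $\mathfrak p$. Fix a rational place $\infty$. Let $\mathcal L(a)$ be the space of functions with no poles outside $\infty$ and with pole order at most $a$ there.

Put $\rho=h^2$, $s=\lceil r/\rho\rceil$ and $U=\mathcal L(s+g-1)$. Riemann–Roch gives two facts.

- We have $\dim U\ge s$. Also $\pi$ is injective on $U$, because $s+g-1<r$.
- The map $\pi:\mathcal L(r+2g-1)\to K$ is onto, because its domain has dimension $r+g$ and its kernel has dimension $g$.

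Call $\alpha\in K$ *good* if $K=\sum_{j=0}^{\rho-1}\alpha^j\pi(U)$.

**Lemma 10.** At least half of the elements of $K$ are good.

*Proof.* Recall that $b_1,\dots,b_t\in K$ are linearly independent over $\mathbb F_Q$ exactly when their Moore determinant $\det(b_l^{Q^\nu})_{0\le\nu<t,\ 1\le l\le t}$ is nonzero.

Choose independent $u_1,\dots,u_s\in\pi(U)$. Partition $\{0,\dots,r-1\}$ into intervals $I_0,\dots,I_{\rho-1}$ of length at most $s$, some possibly empty. Consider

$$\Gamma(Z_0,\dots,Z_{r-1})=\det\big(u_l^{Q^\nu}Z_\nu^{\,j}\big).$$

The rows are indexed by $0\le\nu<r$, and the columns by the $r$ pairs $(j,l)$ with $1\le l\le|I_j|$.

Up to sign, the coefficient of $\prod_j\prod_{\nu\in I_j}Z_\nu^{\,j}$ is

$$\prod_j\det\big(u_l^{Q^\nu}\big)_{\nu\in I_j,\ l\le|I_j|}.$$

Each nonempty factor is a power of a nonzero Moore determinant. So $\Gamma\ne0$.

The degree of $\Gamma$ in each variable is less than $\rho\le Q$. Therefore $\Gamma(Z,Z^Q,\dots,Z^{Q^{r-1}})$ is a nonzero polynomial. Its degree is at most $(\rho-1)(Q^r-1)/(Q-1)\le Q^r/2$. Its value at $\alpha$ is the Moore determinant of the $r$ elements $u_l\alpha^j$. If $\alpha$ is not a root, these elements form a basis of $K$, so $\alpha$ is good. ∎

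**Rewriting the power sums.** Assign distinct nonzero good elements $\alpha_i$ to the items. For each $i$ and each $1\le l\le v$, goodness provides a polynomial $Y_{i,l}(T)$ of degree less than $\rho$, with coefficients in $U$, such that

$$(\pi Y_{i,l})(\alpha_i)=\alpha_i^{Dh^{l-1}}.$$

Here $\pi$ acts on the coefficients.

Put $D'=D+vh\rho\sim D$. Choose $\Xi\subseteq\mathbb F_Q$ of size $D'$, and let $\Lambda_\xi(T)$, for $\xi\in\Xi$, be its Lagrange basis polynomials. Choose $w_{i,\xi}\in\mathcal L(r+2g-1)$ with $\pi(w_{i,\xi})=\Lambda_\xi(\alpha_i)$. For $\xi\in\Xi$ and $e\in E$ define

$$\Phi_{\xi,e}=\sum_ix_i\,w_{i,\xi}\prod_{l=1}^vY_{i,l}(\xi)^{e_l}\in F.$$

Write $\nu\le k$ as in (6). The polynomial $T^j\prod_l(\pi Y_{i,l})(T)^{e_l}$ has degree less than $D'$, and its value at $\alpha_i$ is $\alpha_i^\nu$. Interpolate it on $\Xi$, evaluate at $\alpha_i$, and sum over $i$ with weights $x_i$. This gives

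$$\sum_ix_i\alpha_i^\nu=\sum_{\xi\in\Xi}\xi^j\,\pi(\Phi_{\xi,e}). \tag{8}$$

By (8) and (Newton), it suffices to determine the functions $\Phi_{\xi,e}$.

**Measuring the functions.** They all lie in $\mathcal L(N-1)$, where

$$N=r+2g+vh(s+g-1).$$

Since $s-1\le r/h^2$ and $g\le4r/(P-1)$, we have $N\sim r$. So we can choose $N$ rational places other than $\infty$. A nonzero function in $\mathcal L(N-1)$ has at most $N-1$ zeros. Hence the values at these $N$ places determine each $\Phi_{\xi,e}$ by linear algebra.

Fix $\xi$ and one of these places. The values of $\Phi_{\xi,e}$ there, for $e\in E$, have the form $\sum_ix_iw_iy_i^e$ with known $w_i\in\mathbb F_Q$ and $y_i\in\mathbb F_Q^v$. Two applications of Proposition 9, with $w_i$ and with $-\mathrm iw_i$, give their real and imaginary parts.

Since $\log P/\log k\to\infty$, the total number of tests is

$$(1+o(1))\cdot2D'N\cdot h^v\,\frac{2\log P}{\log k}=(2+o(1))\frac{k\,r\log Q}{\log k}=(2+o(1))\frac{k\log n}{\log k}.$$

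**Running time.** We have $r=O(\log n)$ and $Q^r=O(n^2)$, and $F$ has degree at most $r$ over $\mathbb F_Q(X_0)$. We can enumerate $K$. We can find the required places by decomposing all places of $\mathbb F_Q(X_0)$ of degree at most $r$. These decompositions, the Riemann–Roch spaces and the evaluation maps are computable in polynomial time [19]. The factorizations they need can be done deterministically by Berlekamp's algorithm, since $P\le n$. The remaining steps are linear algebra and Proposition 9. This proves Theorem 3. ∎

## 6. What remains open

For $k=n^\theta$ with fixed $\theta$, we do not determine the non-adaptive *zero-error* constant. Up to $o(k)$, the number of tests lies between $(2/\theta-2)k$ and $\min\{2/\theta+3,\ 4/\theta-4\}\,k$.

Our designs are structured and use exact counts. They do not address noisy tests, or the difficulty of decoding a design with independent random entries.
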